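\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{cite,enumerate}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\FF{{\mathcal F}}
\newcommand\GG{{\mathcal G}}
\newcommand\EE{{\mathcal E}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Tame and elusive extremal multigraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study when Tur\'an problems for multigraphs with edge multiplicity at most $q$ have solutions with a finite description. Brown, Erd\H os and Simonovits showed that they do for $q=2$ and asked about larger $q$. We settle the remaining cases. If $q\le4$, every Tur\'an problem is solved by a blow-up of a finite pattern. If $q\ge5$, some finite family of forbidden multigraphs does not even have a finitely forcible optimum. If $q=3$, the Tur\'an densities are well-ordered, which is the last case of the jumping constant conjecture for multigraphs, and the density of a finite family can be computed exactly. If $q\ge4$, it is undecidable whether the density of a finite family equals $q-1$.
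\end{abstract}

\section{Introduction}

A Tur\'an problem can have complicated optimal solutions, but one expects it to have a simple one as well. For instance, suppose that two vertices may be joined by at most two edges and three vertices may span at most four. An $n$-vertex multigraph of this kind has at most $(1+o(1))\binom n2$ edges. To attain the bound, take disjoint balanced complete bipartite graphs of arbitrary sizes, double their edges, and join vertices of different ones by single edges. However, a single complete bipartite graph already suffices. For simple graphs, the Erd\H os--Stone--Simonovits Theorem~\cite{ES46,ES66} provides an equally simple solution to every Tur\'an problem.

Lov\'asz~\cite{Lbook,LS11} conjectured that a weak form of this holds for all extremal problems on subgraph densities: some optimal solution should be \emph{finitely forcible}, i.e., asymptotically determined by finitely many densities. Grzesik, Kr\'al' and L.~M.~Lov\'asz~\cite{GKL} refuted the conjecture using an elaborate system of density constraints. This raises the question of where finite descriptions cease to exist, especially for problems of the classical kind, in which some configurations are forbidden and the number of edges is maximized. We locate the boundary exactly for multigraphs, where the question is much older than graph limits.

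A \emph{$q$-multigraph} has no loops and at most $q$ edges between any two vertices. Let ${\rm ex}_q(n,\FF)$ be the maximum number of edges in an $n$-vertex $q$-multigraph containing no member of a family $\FF$. The \emph{Tur\'an density} of $\FF$ is
$$\pi_q(\FF)=\lim_{n\to\infty}{\rm ex}_q(n,\FF)\Big/\binom n2.$$
A \emph{blow-up of a finite pattern} is obtained by splitting the vertices into a fixed number of parts and letting the multiplicity of a pair depend only on the parts containing it. Brown, Erd\H os and Simonovits~\cite{BES73,BES85} proved the following three statements for $q=2$, see also Sidorenko~\cite{Sid}. The extension to all $q$ was put forward partly as a conjecture and partly as a question.

\begin{conjecture}[Brown, Erd\H os and Simonovits, see~\cite{BES85,BS84,BS02}]
\label{conj}
The following holds for every $q$.
\begin{enumerate}[(a)]
\item For every family $\FF$, the density $\pi_q(\FF)$ is attained by blow-ups of a finite pattern.
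\item The set of all densities $\pi_q(\FF)$ is well-ordered.
\item There is an algorithm that, given a finite family $\FF$, determines $\pi_q(\FF)$ and an optimal pattern.
\end{enumerate}
\end{conjecture}

Part (b) is the multigraph version of the jumping constant conjecture of Erd\H os. R\"odl and Sidorenko~\cite{RS} disproved it for $q\ge4$. For $q=3$, Horn, La~Fleur and R\"odl~\cite{HLR} verified it for densities in $[0,2)$. To our knowledge, part (b) has remained open for $q=3$, and so have parts (a) and (c) for finite families and every $q\ge3$. Our main result is the following.

\begin{theorem}
\label{thm-main}
Part (a) of Conjecture~\ref{conj} holds if and only if $q\le4$, and each of parts (b) and (c) holds if and only if $q\le3$. Moreover, every finite family of $q$-multigraphs has a finitely forcible optimum if and only if $q\le4$.
\end{theorem}

Theorem~\ref{thm-main} follows from the results just cited together with Theorems~\ref{thm-finite}, \ref{thm-jump}, \ref{thm-undec} and~\ref{thm-elusive}. The two thresholds differ: for $q=4$, a finite optimal pattern always exists and the density is rational, but no algorithm can find either. Undecidability was previously shown for linear inequalities between subgraph densities by Hatami and Norine~\cite{HN}, and for hypergraph Tur\'an densities by Li and Liu~\cite{LL}. Here the objective only counts pairs, and this is also what makes positive results possible.

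The proofs share one point of view. We show that every optimal limit is a weighted countable set of vectors in a Hilbert space, whose inner products count the missing edges. Weak limits of these vectors can serve as additional parts. The difference between a vector and a nearby weak limit is a short vector of an integral lattice. Vectors of squared norm at most two are too rigid to carry a complicated structure, whereas vectors of squared norm three can represent any subcubic graph. The relevant squared norm is $q-1$ for parts (b) and (c), and $q-2$ for part (a).

Several ingredients come from earlier work. The positive definiteness of optimal finite patterns and its link to graph eigenvalues underlie~\cite{Sid,RS,HLR}. Replacing a large clique by an ideal vector goes back to Hoffman~\cite{Hof} and is used for spherical codes in~\cite{BDKS}. In Section~\ref{sec-elusive}, we forbid all small multigraphs absent from an intended construction and apply stability, as Pikhurko~\cite{Pik} did for hypergraphs. We then hide information in twisted double covers, in the spirit of Cai, F\"urer and Immerman~\cite{CFI}.

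Section~\ref{sec-prelim} fixes notation, and Section~\ref{sec-setup} gives the representation by vectors. The positive results are proven in Sections~\ref{sec-finite} and~\ref{sec-jump}, and the negative ones in Sections~\ref{sec-undec} and~\ref{sec-elusive}.

\section{Preliminaries}
\label{sec-prelim}

We write $G(u,v)$ for the multiplicity of a pair in a multigraph $G$. We say that $G$ \emph{contains} $F$ if there is an injection $\varphi:V(F)\to V(G)$ with $F(u,v)\le G(\varphi(u),\varphi(v))$ for all $u\ne v$. Forbidden multigraphs are assumed to have at least one edge. Graphs are simple and subgraphs need not be induced. The \emph{ball} of radius $r$ around a vertex is the subgraph induced by the vertices within distance $r$. The identity matrix is $I$, the all-one matrix is $J$, and $A_\Gamma$ is the adjacency matrix of a graph $\Gamma$.

We need two known results. The first is due to Vijayakumar~\cite{Vij}; a more general statement is proven in~\cite{JP}.

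\begin{theorem}
\label{thm-signed}
There is an integer $n_0$ with the following property. A symmetric matrix with all diagonal entries equal to $2$ and all other entries in $\{-1,0,1\}$ is positive semidefinite if all its principal submatrices of order at most $n_0$ are.
\end{theorem}

A \emph{Wang tile} is a unit square with colored sides. In a tiling, tiles are translated but not rotated, and touching sides have the same color. The second result comes from the standard simulation of Turing machines by tiles, see e.g.~\cite{Yang}. It is often stated for rectangles, but copies of a rectangle with white boundary can be assembled into a square.

\begin{theorem}
\label{thm-wang}
It is undecidable whether a given finite set of Wang tiles can tile some square so that its whole boundary is white.
\end{theorem}

\subsection{Multigraph limits}

A \emph{multigraphon} is a tuple $W=(W_0,\ldots,W_q)$ of symmetric measurable functions $[0,1]^2\to[0,1]$ with sum one. A \emph{$W$-random multigraph} is obtained by sampling independent uniform points of $[0,1]$ and giving each pair $s,s'$ multiplicity $j$ with probability $W_j(s,s')$, independently. The density $d(H,W)$ is the probability that the $W$-random multigraph of order $|V(H)|$ is isomorphic to $H$. Multigraphons with the same densities are \emph{weakly isomorphic}. A multigraphon is \emph{finitely forcible} if finitely many of its densities determine it up to weak isomorphism.

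Every sequence of $q$-multigraphs with orders tending to infinity has a subsequence along which all induced densities converge to those of a multigraphon, and $W$-random multigraphs converge to $W$ almost surely, see~\cite{LS10} and~\cite[Section~17.1]{Lbook}. We call $W$ \emph{$\FF$-free} if $W$-random multigraphs almost surely contain no member of $\FF$. It follows that $\pi_q(\FF)$ is the maximum of the edge density $\sum_jj\int W_j$ over all $\FF$-free multigraphons. Those attaining the maximum are \emph{optimal} for $\FF$.

\subsection{Patterns}

A \emph{pattern} is a finite or countable set $P$ with a symmetric function $D:P\times P\to\{0,\ldots,q\}$, which counts the \emph{missing} edges. It is \emph{loopless} if $D(v,v)=q$ for all $v$. A \emph{weighting} is a probability vector $x$ on $P$, and its \emph{energy} is
$$E(x)=\sum_{u,v\in P}D(u,v)x_ux_v.$$
The corresponding \emph{blow-up} is the multigraphon with parts of sizes $x_v$ and multiplicity $q-D(u,v)$ between the parts $u$ and $v$. Its edge density is $q-E(x)$.

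A multigraph $F$ \emph{maps} to $P$ if there is a function $\varphi:V(F)\to P$, not necessarily injective, with $F(u,v)\le q-D(\varphi(u),\varphi(v))$ for all $u\ne v$. The pattern is \emph{$\FF$-free} if no member of $\FF$ maps to it. This holds if and only if a blow-up with positive weights is $\FF$-free.

For finite $P$, let $\lambda(P)$ be the minimum energy. A minimizer with minimal support is the unique solution, on that support, of the linear equations saying that $\sum x_v=1$ and $Dx$ is constant. Hence $\lambda(P)$ is a rational number that can be computed. We will also use the following \emph{sampling bound}. Choose $n$ points of $P$ independently according to $x$ and regard them as distinct vertices of a loopless pattern. The uniform weighting of this pattern has expected energy at most $E(x)+q/n$.

The next proposition is an easy analogue of a theorem of Lov\'asz and S\'os~\cite{LSos}.

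\begin{proposition}
\label{prop-ff}
Every blow-up $W$ of a finite pattern is finitely forcible.
\end{proposition}

\begin{proof}
Let the pattern have $r$ vertices. Two vertices of a multigraph are twins if they have the same multiplicity to every other vertex. This is an equivalence relation, and having more than $r$ classes is witnessed by at most $(r+1)^2$ vertices. Suppose that $W'$ agrees with $W$ on all densities of that order. Then $W'$-random multigraphs almost surely have at most $r$ classes. Passing to their limit, we see that $W'$ is weakly isomorphic to a blow-up of an $r$-vertex pattern. There are finitely many such patterns, and for each of them $d(H,W')-d(H,W)$ is a polynomial in the weights. By Hilbert's Basis Theorem, all these polynomials vanish as soon as suitable finitely many do.
\end{proof}

\section{General setup}
\label{sec-setup}

A set of vectors whose inner products, including the squared norms, lie in $\{0,\ldots,q\}$ is regarded as a pattern with $D(u,v)=\ip uv$.

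\begin{lemma}
\label{lm-gram}
Let $W$ be optimal for a family $\FF$, and let $\lambda=q-\pi_q(\FF)$. Then $W$ is almost everywhere equal to the blow-up of an $\FF$-free pattern $V\subseteq\ell^2$ with a positive weighting $x$. The vector $p=\sum x_vv$ satisfies $\ip pv=\|p\|^2=\lambda$ for every $v\in V$.
\end{lemma}

\begin{proof}
Let $m(s,s')$ be the largest $j$ with $W_j(s,s')>0$. The multigraphon that always uses the multiplicity $m(s,s')$ is $\FF$-free, so it equals $W$ almost everywhere by optimality. Set $K=q-m$.

Sampling the vertices with any probability density $f$ still gives $\FF$-free multigraphs almost surely. Hence $\ip f{Kf}\ge\lambda$, with equality for $f=1$. Taking $f=1+\eps g$, where $g$ is bounded and has mean zero, we obtain $K1=\lambda$ and $\ip g{Kg}\ge0$. So $K$ is a positive semidefinite operator on $L^2[0,1]$. Let $\mu_i$ be its eigenvalues and $f_i$ its orthonormal eigenfunctions. The compression of $K$ to the step functions of any dyadic partition has trace at most $q$, and Fatou's Lemma yields $\sum\mu_i\le q$. Therefore $v_s=(\sqrt{\mu_i}f_i(s))_i$ lies in $\ell^2$ and $K(s,s')=\ip{v_s}{v_{s'}}$ almost everywhere.

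Let $V$ be the support of the distribution of $v_s$. By continuity, $\ip uv\in\{0,\ldots,q\}$ for all $u,v\in V$, including $u=v$. Distinct points of $V$ are thus at distance at least one. So $V$ is countable and each of its points has positive probability. The last claim restates $K1=\lambda$.
\end{proof}

\begin{lemma}
\label{lm-loopless}
It holds that $\pi_q(\FF)>\alpha$ if and only if some finite loopless $\FF$-free pattern $P$ has $\lambda(P)<q-\alpha$. If $P$ is a finite pattern and $\lambda(P)<\lambda(P')$ for every non-empty proper subpattern $P'$, then $D$ is the Gram matrix of distinct vectors.
\end{lemma}

\begin{proof}
For the first claim, take a blow-up in one direction, and apply the sampling bound to the pattern from Lemma~\ref{lm-gram} in the other. For the second claim, a minimizer has full support, so $D$ is positive semidefinite by the argument above. If two of the vectors were equal, their weights could be merged.
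\end{proof}

\section{Finite optima}
\label{sec-finite}

In this section, we prove part (a) of Conjecture~\ref{conj} for $q\le4$. We first show that a summable flow with finitely many sources and sinks can be rerouted along finitely many walks.

\begin{lemma}
\label{lm-flow}
Let $(\eps_a)$ be an orthonormal system, and let $T$ be a countable set split into finitely many classes. For $v\in T$, let $e_v$ have the form $\pm\eps_a$ or $\pm\eps_a\pm\eps_b$ with $a\ne b$, and let the numbers $x_v>0$ be summable. If $z=\sum x_ve_v$ has finitely many non-zero coordinates, then $z=\sum y_ve_v$ for a finitely supported $y\ge0$ whose sum over each class is at most that of $x$.
\end{lemma}

\begin{proof}
By adding one new basis vector to every $e_v$ of the first form, we may assume that each $v$ has two \emph{ends} $(a,\sigma)$, consisting of a coordinate and a sign. Let $A_0$ be the support of $z$. For $a\notin A_0$, the ends $(a,+)$ and the ends $(a,-)$ have the same total weight, which we denote by $w_a$.

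An \emph{arc} is an element $v\in T$ with an ordering of its ends, and it has mass $x_v/2$. We define a finite measure on walks. A walk starts with an arc whose first end lies in $A_0$, chosen according to its mass. After an arc with last end $(a,\sigma)$, the walk stops if $a\in A_0$. Otherwise it continues with an arc $v$ with first end $(a,-\sigma)$, chosen with probability $x_v/w_a$.

If $\mu$ is the vector of masses, $\mu_0$ the starting measure and $\Pi$ the transition matrix, then $\mu=\mu_0+\mu\Pi$. Hence $\sum_n\mu_0\Pi^n\le\mu$, i.e., the integral of the number of visits to an arc is at most its mass. In particular, the length of the walk is integrable and almost every walk stops. The arcs ending in $A_0$ have the same total mass as those starting in $A_0$. So each of them is the last arc of a set of walks of measure exactly its mass.

Associate with a finite walk the sum of its vectors $e_v$ and the numbers of its arcs in the individual classes. Only the first and the last end contribute to the sum, so these data lie in a finite-dimensional space. Their integral consists of $z$ and of numbers not exceeding the sums of $x$ over the classes. The mean of an integrable random vector in $\RR^d$ lies in the convex hull of its values. Hence the integral is a non-negative combination of the data of finitely many walks, and this combination defines $y$.
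\end{proof}

\begin{theorem}
\label{thm-finite}
If $q\le4$, then every family $\FF$ of $q$-multigraphs has an optimal multigraphon that is a blow-up of a finite pattern. In particular, $\pi_q(\FF)$ is rational and $\FF$ has a finitely forcible optimum.
\end{theorem}

\begin{proof}
Take $V$, $x$, $p$ and $\lambda$ from Lemma~\ref{lm-gram}. If $\lambda=0$, then $V=\{0\}$, so assume that $\lambda>0$. Let $\overline V$ be the weak closure of $V$, which is weakly compact. The inner product is weakly continuous in each variable. Hence $\overline V$ is a pattern and $\ip pv=\lambda$ on $\overline V$.

The pattern $\overline V$ is $\FF$-free. Indeed, suppose that $F$ maps to $\overline V$. The image of any one vertex can be replaced by a point of $V$ having the same inner products with the images of the other vertices, because these products are integers. Doing so for each vertex in turn maps $F$ to $V$.

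It thus suffices to write $p$ as a finite non-negative combination of vectors from $\overline V$. The inner product with $p$ shows that the coefficients sum to one, so they form a weighting with energy $\lambda$.

\emph{Removing unit vectors.} Let $U_1$ be the set of unit vectors in $\overline V$. They are pairwise orthogonal and have inner product $\lambda$ with $p$, so $U_1$ is finite. Let $V'$ consist of the vectors of $V$ orthogonal to $U_1$. Split $V\setminus V'$ into sets $N_u$, $u\in U_1$, such that $\ip vu\ge1$ for $v\in N_u$. Let $m_u$ be the weight of $N_u$, and let $p_u$ and $p'$ be the sums of $x_vv$ over $N_u$ and $V'$. As all inner products are non-negative and $\|p_u\|\ge\ip{p_u}u\ge m_u$, we have
$$\|p\|^2\ge\sum_{u\in U_1}m_u^2+\|p'\|^2=\|\tilde p\|^2,\qquad\mbox{where }\ \tilde p=\sum_{u\in U_1}m_uu+p'.$$
Since $\ip p{\tilde p}=\|p\|^2$, it follows that $p=\tilde p$.

The weak closure $\overline{V'}$ contains neither zero nor a unit vector. It is covered by the relatively open sets $\{v:\ip vu=\|u\|^2\}$ with $u\in\overline{V'}$. Take a finite subcover, indexed by $U_2$, and assign each $v\in V'$ to some $u(v)\in U_2$ whose set contains $v$. The vector $e_v=v-u(v)$ satisfies
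$$\|e_v\|^2=\|v\|^2-\|u(v)\|^2\le q-2\le2\qquad\mbox{and}\qquad\ip p{e_v}=0.$$
For $u\in U_2$, let $m_u$ be the total weight assigned to $u$. With $U=U_1\cup U_2$,
\begin{equation}
\label{eq-p}
p=\sum_{u\in U}m_uu+\sum_{v\in V'}x_ve_v.
\end{equation}
We will find a finitely supported $y\ge0$ on $V'$ such that $\sum y_ve_v=\sum x_ve_v$ and $\sum_{u(v)=u}y_v\le m_u$ for each $u\in U_2$. Substituting in \eqref{eq-p} then gives the required combination.

\emph{The structure of the short vectors.} Let $L$ be the group generated by the vectors $e_v$, and let $\overline L$ be the group of weak limits of sequences from $L$. The vectors of $\overline L$ are orthogonal to $p$ and have integer inner products with $\overline L\cup U$. So the unit vectors of $\overline L$ are the vectors $\pm\eps_a$ for an orthonormal system $(\eps_a)$. If $e_v$ is not orthogonal to $\eps_a$, then one of $e_v\pm\eps_a$ has squared norm at most one, so $e_v$ has a form allowed in Lemma~\ref{lm-flow}. Let $T$ be the set of such $v$, and let $R$ be the set of the remaining non-zero vectors $e_v$. The vectors of $R$ have squared norm two and are orthogonal to every $\eps_a$.

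Join two vectors of $R$ if they are not orthogonal. We claim that the components of this graph are finite. For $e\in R$, only finitely many $f\in L$ satisfy $\|f\|^2=2$ and $\ip ef=-1$. Otherwise a sequence of distinct such vectors converges weakly, but not in norm. Its limit has integer squared norm less than two and inner product $-1$ with $e$, so it is a unit vector not orthogonal to $e$, which is impossible. Thus the graph is locally finite, and an infinite component would contain an infinite induced path $f_0,f_1,\ldots$. After changing signs, $\ip{f_i}{f_{i+1}}=-1$ for all $i$. The vectors $f_1+\cdots+f_j$ are then distinct, have squared norm two, and have inner product $-1$ with $f_0$. This contradiction proves the claim.

By Bessel's Inequality, all but finitely many components are orthogonal to $U$. If $C$ is such a component and $z_C=\sum_{e_v\in C}x_ve_v$, then \eqref{eq-p} gives $\|z_C\|^2=\ip p{z_C}=0$. Set $y_v=0$ if $e_v$ is zero or lies in such a component. Set $y_v=x_v$ for the finitely many $v$ with $e_v$ in another component. Finally, by \eqref{eq-p}, the coordinate of $\sum_{v\in T}x_ve_v$ at $\eps_a$ vanishes whenever $\eps_a$ is orthogonal to $U$, which holds for all but finitely many $a$. Lemma~\ref{lm-flow}, with the classes given by $u(v)$, defines $y$ on $T$.
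\end{proof}

\section{Jumps}
\label{sec-jump}

Throughout this section, $q=3$. For a finite loopless pattern $P$, set
$$\theta(P)=\frac1{\lambda(P)}=\max_{x\ge0}\Big(2\sum_vx_v-E(x)\Big),$$
where the maximum is over all non-negative vectors, and set $\theta(\emptyset)=0$. If $P$ is split into $P_0$ and $P_1$, then $\theta(P)\le\theta(P_0)+\theta(P_1)$, with equality when $D$ vanishes on $P_0\times P_1$. A \emph{$j$-clique} is a set on whose pairs of distinct elements $D$ equals $j$.

\begin{lemma}
\label{lm-typical}
Let $P$ be a loopless pattern formed by vectors, and let each of $K,K'\subseteq P$ be a finite $1$-clique or $2$-clique with at least $m$ elements. For every $v\in P$, the function $\ip v\cdot$ is constant on all but at most $24$ elements of $K$. The inner product is constant on all but at most a $96/m$ fraction of $K\times K'$.
\end{lemma}

\begin{proof}
Suppose that $A,B\subseteq K$ are sets of size $s$ and $\ip va>\ip vb$ for all $a\in A$ and $b\in B$. The vector $\sum_Aa-\sum_Bb$ has squared norm at most $4s$ and inner product at least $s$ with $v$. Hence $s\le12$. It follows that at most $12$ values lie on either side of a median, which gives the first claim. Changing one coordinate at a time, we see that two random pairs from $K\times K'$ have different inner products with probability at most $96/m$. This gives the second claim.
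\end{proof}

\begin{lemma}
\label{lm-bounded}
For every real $\tau$, there is an integer $N(\tau)$ such that every finite loopless pattern $P$ with $\theta(P)>\tau$ has a subpattern $P'$ with $|P'|\le N(\tau)$ and $\theta(P')>\tau$. For rational $\tau$, such an integer can be computed.
\end{lemma}

\begin{proof}
The claim is trivial for $\tau\le0$. Let $\tau>0$ and assume that it holds for $\tau-1$. By \emph{bounded} we mean bounded in terms of $\tau$. All bounds below come from Ramsey's Theorem or from inspecting finitely many matrices, so they can be computed when $\tau$ is rational.

We may assume that $P$ is minimal. By Lemma~\ref{lm-loopless}, it consists of vectors of squared norm three with pairwise inner products in $\{0,1,2\}$. A $0$-clique of size $s$ has $\theta=s/3$, so we may assume that all $0$-cliques have size at most $3\tau$. Let $M$ be a sufficiently large bounded integer.

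\emph{Case 1: $P$ has a $1$-clique $K$ of size $M$.} Let $P_0$ consist of the vectors orthogonal to all but at most $24$ elements of $K$, and let $P_1=P\setminus P_0$. Consider $T\subseteq P_1$ with $|T|\le n_0$. By Lemma~\ref{lm-typical}, there is $K'\subseteq K$ of size at least $M-24n_0$ on which $\ip v\cdot$ is a positive constant for each $v\in T$. The mean $k$ of $K'$ has squared norm $1+2/|K'|$. As $3\|k\|^2<4$, we get $\ip vk=1$ for all $v\in T$. So for all real numbers $y_v$,
$$\Big\|\sum_{v\in T}y_vv\Big\|^2\ge\frac{\big(\sum_{v\in T}y_v\big)^2}{1+2/|K'|}.$$
There are finitely many possibilities for the matrix $D-J$ on $T$, so it is positive semidefinite if $M$ is large. By Theorem~\ref{thm-signed}, $D-J$ is positive semidefinite on $P_1$, and therefore $\theta(P_1)\le1$.

It follows that $\theta(P_0)>\tau-1$. So there is $S\subseteq P_0$ with $|S|\le N(\tau-1)$ and $\theta(S)\ge\tau-1+\delta$, where $\delta>0$ depends only on $\tau$. The set $K''$ of elements of $K$ orthogonal to $S$ has size at least $M-24N(\tau-1)$. For large $M$,
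$$\theta(S\cup K'')=\theta(S)+\frac{|K''|}{|K''|+2}>\tau.$$

\emph{Case 2: $P$ has no $1$-clique of size $M$.} By Ramsey's Theorem, there is a bounded $r$ such that any $r$ vectors of $P$ include two with inner product $2$. We will choose bounded integers $m_r\le m_{r-1}\le\cdots\le m_0$ in this order, starting with a large $m_r$.

Consider the vectors of $P$ and the means of $2$-cliques of size at least $m\ge m_r$. By Lemma~\ref{lm-typical}, the inner product of any two of these is within $300/m$ of an integer. We write $[u,v]$ for the integer nearest to $\ip uv$. Call two such cliques \emph{separated} if their means satisfy $[k,k']\le1$. There are no $r$ pairwise separated cliques, since with positive probability their random representatives would have pairwise inner products at most one. Let $s<r$ be the largest integer such that there exist $s$ pairwise separated $2$-cliques of size at least $m_s$, and let $k_1,\ldots,k_s$ be their means.

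We have $[k_i,k_i]=2$, and $[v,k_i]\le2$ for $v\in P$ by the Cauchy--Schwarz Inequality. Let $R$ be the set of $v\in P$ with $[v,k_i]\le1$ for all $i$. By the choice of $s$, the set $R$ has no $2$-clique of size $m_{s+1}$. So $|R|$ is bounded in terms of $r$ and $m_{s+1}$.

For $v\in P\setminus R$, choose $k(v)\in\{k_1,\ldots,k_s\}$ with $[v,k(v)]=2$ and set $e_v=v-k(v)$. All inner products of these vectors are close to integers, and $[e_v,e_v]=1$. Thus $[e_v,e_w]\in\{0,\pm1\}$, and it is non-zero exactly when $e_v$ is close to $\pm e_w$. This is an equivalence relation, and the matrix $([e_v,e_w])$ is block diagonal with positive semidefinite blocks of rank one. Each class has at most $2s$ elements, because distinct $v,w$ with $k(v)=k(w)$ satisfy $\|e_v-e_w\|^2\ge2$. Vectors $e_v$ from different classes are nearly orthonormal. Hence, for each $y\in R\cup\{k_1,\ldots,k_s\}$, at most three classes contain an element $v$ with $[y,e_v]\ne0$. Add all such classes to $R$, and call the resulting set $R'$.

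Let $Q$ be the pattern on $R'\cup\{k_1,\ldots,k_s\}$ given by $[\cdot,\cdot]$. We have $[y,e_v]=0$ for all $y\in Q$ and $v\in P\setminus R'$. Given a weighting $x$ of $P$, obtain a weighting $x'$ of $Q$ by moving the weight of each $v\notin R'$ to $k(v)$. Then
$$E(x)=E(x')+\sum_{v,w\notin R'}[e_v,e_w]x_vx_w\ge E(x').$$
So $\lambda(Q)<1/\tau$. As $|Q|$ is bounded in terms of $r$ and $m_{s+1}$, we even have $\lambda(Q)\le1/\tau-\delta_s$, where $\delta_s>0$ depends only on $\tau$ and $m_{s+1}$. We choose $m_s\ge600/\delta_s$. Since the means are convex combinations of vectors of $P$,
$$\lambda(P)\le\lambda(Q)+300/m_s\le1/\tau-\delta_s/2.$$
The sampling bound with $n>6/\delta_s$ now gives the required subpattern.
\end{proof}

\begin{theorem}
\label{thm-jump}
For every $\alpha\in[0,3)$, there is $c>0$ such that no density $\pi_3(\FF)$ lies in $(\alpha,\alpha+c)$. In particular, these densities are well-ordered. Every family of $3$-multigraphs has a finite subfamily with the same density. The density and an optimal finite pattern of a finite family can be computed.
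\end{theorem}

\begin{proof}
Let $\tau=1/(3-\alpha)$, and list all loopless patterns $P$ with $|P|\le N(\tau)$ and $\theta(P)>\tau$. By Lemmas~\ref{lm-loopless} and~\ref{lm-bounded}, $\pi_3(\FF)>\alpha$ if and only if a listed pattern is $\FF$-free. The list is finite, which gives the first claim. If $\pi_3(\FF)=\alpha$, choose for each listed pattern a member of $\FF$ that maps to it. These members form a finite family of density $\alpha$. If $\pi_3(\FF)=3$, take the empty family.

Given a finite family $\FF$, enumerate all finite $\FF$-free patterns $P$ and compute $\alpha=3-\lambda(P)$. Stop if $\alpha=3$, or if the list for $\alpha$ shows that $\pi_3(\FF)\le\alpha$. By Theorem~\ref{thm-finite}, this procedure terminates.
\end{proof}

\section{Undecidability}
\label{sec-undec}

This section is devoted to the following theorem.

\begin{theorem}
\label{thm-undec}
For every $q\ge4$, it is undecidable whether a given finite family $\FF$ of $q$-multigraphs satisfies $\pi_q(\FF)=q-1$.
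\end{theorem}

Set $t=q-1\ge3$. We first pass to a question about eigenvalues, using the patterns that underlie the example in~\cite{RS}.

\begin{lemma}
\label{lm-spectral}
Let $\GG$ be a family of graphs, each with an edge. Obtain $\FF$ from $\GG$ by giving edges multiplicity $q$ and non-edges multiplicity one. Then $\pi_q(\FF)\ge q-1$. The inequality is strict if and only if some finite $\GG$-free graph has spectral radius greater than $t$.
\end{lemma}

\begin{proof}
If $\Gamma$ is $\GG$-free, the loopless pattern with $D=J+tI-A_\Gamma$ is $\FF$-free, because a map from a member of $\FF$ would be injective. Its energy is $1+t\|x\|^2-x^TA_\Gamma x$. Large edgeless graphs give the inequality, and a non-negative eigenvector with eigenvalue greater than $t$ makes it strict.

Conversely, if it is strict, take a minimal finite loopless $\FF$-free pattern with $\lambda<1$. By Lemma~\ref{lm-loopless}, $D(u,v)<q$ for $u\ne v$. So the graph $\Gamma$ of pairs with $D(u,v)=0$ is $\GG$-free. Since $D\ge J+tI-A_\Gamma$ entrywise, $\Gamma$ has spectral radius greater than $t$.
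\end{proof}

Fix a finite set of Wang tiles. We will compute a finite family $\GG$ such that some finite $\GG$-free graph has spectral radius greater than $t$ if and only if some square has a tiling with white boundary. Theorem~\ref{thm-undec} then follows from Theorem~\ref{thm-wang} and Lemma~\ref{lm-spectral}.

\subsection{Proof of Theorem~\ref{thm-undec} -- local rules}

A \emph{symbol} consists of a tile and bits $\alpha_1,\alpha_2,\alpha_3,\omega_1,\omega_2,\omega_3,\delta$. A tiling of $\{0,\ldots,n\}^2$ assigns a symbol to each $z\in\{0,\ldots,n\}^3$. Its tile is the one at $(z_1,z_2)$, and the bits $\alpha_i$, $\omega_i$ and $\delta$ indicate that $z_i=0$, that $z_i=n$, and that $z_1=z_2=z_3$, respectively.

We now explain how symbols are read from a graph. A \emph{node} is a vertex lying in no triangle. A \emph{bead} is a copy of $K_{t+1}$ minus an edge, and its \emph{terminals} are the ends of the missing edge. A \emph{chain} of length $j$ between two nodes consists of $j$ disjoint beads connected in series between the nodes by $j+1$ edges, one at each terminal. Fix distinct integers greater than one, one for each symbol and one for each of five \emph{kinds} $a_2,a_3,b_1,b_2,b_3$. A chain of one of these lengths has the corresponding kind, and lengths assigned to symbols have a sixth kind $a_1$.

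Each kind defines a partial involution on the nodes. It swaps the ends of a chain of that kind, provided that neither of them is an end of another such chain. A \emph{site} is a node at which $a_1$, $a_2$ and $a_3$ are all defined, and its symbol is given by its $a_1$-chain. The partial maps $\sigma_i=a_{i+1}\circ b_i\circ a_i$, with indices modulo three, are injective. The \emph{rules} at a site $c$ are as follows.
\begin{enumerate}[(R1)]
\item If $\omega_i(c)=0$, then $\sigma_ic$ is a site with $\alpha_i=0$, and it agrees with $c$ in $\alpha_j$ and $\omega_j$ for $j\ne i$.
\item If $i\ne j$ and $\omega_i(c)=\omega_j(c)=0$, then $\sigma_i\sigma_jc$ and $\sigma_j\sigma_ic$ are defined and equal.
\item If $\delta(c)=1$, then $\omega_1(c)=\omega_2(c)=\omega_3(c)$. If in addition these bits are zero, then $\sigma_1\sigma_2\sigma_3c$ is a site with $\delta=1$.
\item Let $i\in\{1,2\}$. The back side of the tile of $c$ in direction $i$ is white if $\alpha_i(c)=1$. Its front side is white if $\omega_i(c)=1$, and otherwise it matches the back side of the tile of $\sigma_ic$.
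\end{enumerate}
An \emph{origin} is a site with $\alpha_1=\alpha_2=\alpha_3=\delta=1$.

Let $R_0=3\ell+2$, where $\ell$ is the largest length used. Choose $R\ge10R_0$ so that the ball of radius $R-1$ around a vertex determines whether it is a site, whether it obeys the rules, and whether it is within distance $R_0$ of an origin. In a graph of maximum degree $t$, a vertex is \emph{deep} if all vertices within distance $R$ have degree $t$.

An integer $h\ge2$ will be computed from $t$ and $R$ at the end of the proof. Let $\GG$ consist of all graphs $G$ with at most $(t+1)^{2h+R+3}$ vertices that have one of the following properties.
\begin{enumerate}[(G1)]
\item $G$ has a vertex of degree at least $t+2$, or a vertex of degree $t+1$ with no neighbor of degree one.
\item $G$ has two vertices of degree $t+1$ within distance $2h$, or a vertex of degree $t+1$ whose ball of radius $h$ contains a cycle.
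\item $G$ has maximum degree $t$ and has a deep site violating a rule.
\item $G$ arises by attaching a pendant edge to a vertex $o$ of degree $t$ in a graph $G'$ of maximum degree $t$, and $G'$ has a deep vertex at distance $h$ from $o$ with no origin within distance $R_0$.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm-undec} -- a tiling exists}

Suppose that $\{0,\ldots,n\}^2$ has a tiling with white boundary. For each $z\in\{0,\ldots,n\}^3$, take nodes $c_z,p_{z,1},p_{z,2},p_{z,3}$. Join $c_z$ to $p_{z,i}$ by an $a_i$-chain, where the $a_1$-chain records the symbol of $z$. If $z_i<n$, join $p_{z,i}$ to $p_{z+e_i,i+1}$ by a $b_i$-chain, where $e_i$ is the $i$-th unit vector. The sites are the nodes $c_z$, we have $\sigma_ic_z=c_{z+e_i}$, and all rules hold.

Take a rooted tree whose leaves all have depth $h$ and whose other vertices have degree $t$. Join each leaf to the node $p_{0,1}$ in its own copy of the graph just described. Then take two copies of the result, and join each vertex of degree $d<t$ to its counterpart by $t-d$ chains of length one. We obtain a connected $t$-regular graph $\Gamma'$ in which all sites obey the rules. Attach a pendant edge to one of the two roots to get $\Gamma$. By the Perron--Frobenius Theorem, $\Gamma$ has spectral radius greater than $t$.

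Clearly no subgraph of $\Gamma$ satisfies (G1) or (G2). Let $v$ be deep in a subgraph of maximum degree $t$. In that subgraph, every vertex within distance $R-1$ of $v$ has $t$ neighbors of degree $t$, and these must be its neighbors in $\Gamma'$. So the ball of radius $R-1$ around $v$ is the same as in $\Gamma'$. This excludes (G3). It also excludes (G4), because every path of length $h$ from the root ends at a leaf of the tree, which is within distance $R_0$ of an origin. Hence $\Gamma$ is $\GG$-free.

\subsection{Proof of Theorem~\ref{thm-undec} -- no tiling exists}

Suppose that no square has a tiling with white boundary, and let $\Gamma$ be a finite $\GG$-free graph. Call its vertices of degree $t+1$ \emph{hubs}. Delete one pendant neighbor of each hub to get a graph $\Gamma'$ of maximum degree at most $t$. Extend $\Gamma'$ to a $t$-regular graph $\Gamma^+$ by attaching disjoint infinite trees, and call the new vertices the \emph{ground}. Let $x$ be a real vector on $V(\Gamma)$, extended by zero to the ground, and set
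$$\EE=\sum_{uv\in E(\Gamma^+)}(x_u-x_v)^2.$$
Minimizing over the values at the deleted vertices gives
\begin{equation}
\label{eq-hubs}
t\|x\|^2-x^TA_\Gamma x\ge\EE-\frac1t\sum_{o\ \rm hub}x_o^2.
\end{equation}
We show that the right side is non-negative. Below, $C$ stands for various explicit constants depending only on $t$ and $R$. Applying the Cauchy--Schwarz Inequality along shortest paths, we get
\begin{equation}
\label{eq-near}
\sum_{v\in A}x_v^2\le C\Big(\EE+\sum_{v\in B}x_v^2\Big)
\end{equation}
whenever every vertex of $A$ is within distance $2R+1$ of $B$ in $\Gamma^+$. In particular, the set $Z$ of vertices within distance $2R+1$ of the ground satisfies $\sum_Zx_v^2\le C\EE$.

An \emph{$n$-cube} is a map $\varphi$ from $\{0,\ldots,n\}^3$ to the sites of $\Gamma^+$ such that
\begin{itemize}
\item $\varphi(0)$ is an origin and $\delta(\varphi(n,n,n))=1$,
\item $\alpha_i(\varphi(z))=1$ if and only if $z_i=0$, and
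\item if $z_i<n$, then $\omega_i(\varphi(z))=0$ and $\varphi(z+e_i)=\sigma_i\varphi(z)$.
\end{itemize}
The site $\varphi(z)$ determines $z_i$ as the number of applications of $\sigma_i^{-1}$ needed to reach $\alpha_i=1$. It then determines $\varphi(0)$. So cubes are injective, and cubes with different origins have disjoint images.

An $n$-cube that avoids $Z$ extends to an $(n+1)$-cube. Indeed, all sites within distance $R$ of its image are deep, so they obey the rules. By (R1), the bit $\omega_i$ is constant on the face $z_i=n$, and by (R3) the three constants are equal. If they were one, (R4) would give a tiling of a square with white boundary. So they are zero, and (R1)--(R3) provide the next layer. Every origin forms a $0$-cube and $\Gamma$ is finite. Hence every origin has a cube that meets $Z$.

The reason for using three dimensions is that every real function $f$ on $\{0,\ldots,n\}^3$ satisfies
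\begin{equation}
\label{eq-cube}
(f(z)-f(z'))^2\le C\,\EE(f)
\end{equation}
for all $z$ and $z'$, where $\EE(f)$ is the sum of squared differences over the edges of the grid. To see this, take nested subcubes containing $z$ with $\min\{2^j,n+1\}$ points on a side. By the discrete Poincar\'e Inequality, the means of $f$ on consecutive subcubes differ by at most $C(4^j\EE(f)/8^j)^{1/2}$, and these bounds are summable.

Apply \eqref{eq-cube} to each origin and a point of $Z$ in its cube. The cubes are disjoint and their adjacent points are within distance $R$ in $\Gamma^+$. Hence the sum of $x_v^2$ over all origins is at most $C\EE$. Let $S$ be the set of vertices of $\Gamma^+$ at distance $h$ from a hub. Since (G4) is excluded, each vertex of $S$ lies in $Z$ or is within distance $R_0$ of an origin. By \eqref{eq-near}, $\sum_Sx_v^2\le C_0\EE$, where $C_0$ depends only on $t$ and $R$.

Since (G2) is excluded, the balls of radius $h$ around the hubs in $\Gamma^+$ are disjoint trees. Each has $n_j=t(t-1)^{j-1}$ edges at depth $j$, and $\sum_j1/n_j\le2/3$. The difference between $x_o$ and the mean of $x$ over the leaves of its tree is the sum over $j$ of the mean increments at depth $j$. So its square is at most $2/3$ times the contribution of the tree to $\EE$. Summing over the hubs yields
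$$\sum_{o\ \rm hub}x_o^2\le\frac43\EE+\frac2{n_h}\sum_{v\in S}x_v^2\le\Big(\frac43+\frac{2C_0}{n_h}\Big)\EE.$$
We choose $h$ so that $n_h\ge2C_0$. Then \eqref{eq-hubs} is non-negative and $\Gamma$ has spectral radius at most $t$. This completes the proof of Theorem~\ref{thm-undec}.

\section{Elusive optima}
\label{sec-elusive}

In this section, we prove that Theorem~\ref{thm-finite} is best possible in a strong sense.

\begin{theorem}
\label{thm-elusive}
For every $q\ge5$, there is a finite family $\FF$ of $q$-multigraphs with the following property. For every optimal multigraphon $W$ and every $K$, there is an optimal multigraphon that is not weakly isomorphic to $W$ but has the same densities of all multigraphs with at most $K$ vertices. In particular, no optimal multigraphon is finitely forcible, and none is a blow-up of a finite pattern. For $q=5$, the density $\pi_q(\FF)$ is irrational.
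\end{theorem}

Throughout the proof, $t=q-2\ge3$.

\subsection{Proof of Theorem~\ref{thm-elusive} -- models}

A \emph{model} is an infinite subcubic graph with seven vertex colors $O$, $A$, $B$, $C$, $X$, $Y$ and $Z$, constructed as follows. It has a root $o$ and a \emph{cell} $(n,i)$ for every \emph{level} $n\ge0$ and every $i\in\ZZ/(3\cdot2^n)\ZZ$. Each cell has vertices $a,b,c^0,c^1,\xi,y^+,y^-,z^+,z^-$ and edges
$$ab,\quad bc^0,\quad bc^1,\quad a\xi,\quad \xi y^+,\quad \xi y^-,\quad y^+z^+,\quad y^-z^-.$$
The vertex $\xi$ has color $X$, and all other vertices are colored by their letters. The root is adjacent to the three vertices $a$ of level zero. The vertex $c^j$ of the cell $(n,i)$ is adjacent to the vertex $a$ of its \emph{child} $(n+1,2i+j)$. Finally, the two $Z$-vertices of $(n,i)$ are joined to the two $Y$-vertices of $(n,i+1)$ by a perfect matching. Models differ only in the choice of these matchings.

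We next define positive ratios $\rho$ on ordered pairs of adjacent colors, with reciprocal values on reversed pairs. Set
\begin{gather*}
\rho(Y,Z)=\frac2t,\qquad\rho(X,Y)=\eta=\frac1{t-4/t},\qquad\rho(A,X)=\zeta=\frac1{t-2\eta},\\
\rho(B,C)=\gamma=\frac1{t-g},\qquad\rho(A,B)=\beta=\frac1{t-2\gamma},\qquad\rho(O,A)=\rho(C,A)=g,
\end{gather*}
where $g\in(0,5/9]$ solves $g=1/(t-\beta-\zeta)$. A solution exists by continuity: we have $\eta\le3/5$ and $\zeta\le5/9$, and every $g\in[0,5/9]$ gives $\gamma\le9/22$, $\beta\le11/24$ and $1/(t-\beta-\zeta)<5/9$. For adjacent vertices, we write $\rho(u,v)$ for the ratio of their colors. In a model, the sum of $\rho(v,u)$ over the neighbors $u$ of $v$ equals $3g$ if $v=o$, and equals $t$ otherwise.

Let $\Gamma$ be any countable colored subcubic graph that has a single vertex $o$ of color $O$ and in which $\rho$ is defined on every edge. The pattern $P_\Gamma$ consists of the vertices of $\Gamma$ and of six \emph{reservoirs}, one of each color other than $O$, with
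$$D(u,v)=\begin{cases}
q&\mbox{if $u=v\in V(\Gamma)$,}\\
0&\mbox{if $uv\in E(\Gamma)$,}\\
2&\mbox{for all other pairs of the same color,}\\
1&\mbox{for all other pairs of different colors.}
\end{cases}$$
Let $s_v=t-\sum_u\rho(v,u)$ for $v\ne o$ and $s_o=3g-\sum_u\rho(o,u)$, where the sums are over the neighbors. Set
$$\kappa=\frac1{1+t-3g},\qquad\mu=\frac1{6+\kappa},\qquad\lambda^*=1+\mu.$$
If $x$ is a weighting and $m_c$ is the total weight of a color $c$, then
\begin{align}
E(x)&=1+\sum_cm_c^2+t\sum_{v\in V(\Gamma)}x_v^2-2\sum_{uv\in E(\Gamma)}x_ux_v\nonumber\\
&=\lambda^*+\sum_{c\ne O}(m_c-\mu)^2+\frac{(x_o-\kappa\mu)^2}\kappa\nonumber\\
&\qquad+\sum_{v\in V(\Gamma)}s_vx_v^2+\sum_{uv\in E(\Gamma)}\frac{(x_v-\rho(u,v)x_u)^2}{\rho(u,v)}.\label{eq-sos}
\end{align}

Now let $\Gamma$ be a model, so that all $s_v$ vanish. Give the root weight $\kappa\mu$ and extend the weights by $x_v=\rho(u,v)x_u$. This is consistent, and the weight of a vertex depends only on its color and level. As $2g\beta\gamma\le1/4$, the $A$-vertices have total weight at most $4g\kappa\mu$. This is less than $\mu$ because $7g<4$. In each cell, every other color has smaller total weight than the vertex $a$. So the reservoirs can be given positive weights that make $m_c=\mu$ for all $c\ne O$. By \eqref{eq-sos}, the resulting weighting $x^\Gamma$ is the unique minimizer, and its energy is $\lambda^*$. Let $W_\Gamma$ be the corresponding blow-up.

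Since $x^\Gamma$ is a positive minimizer, $Dx^\Gamma$ is constantly $\lambda^*$. Moreover, $D$ is positive semidefinite, because $\Gamma$ is subcubic and $t\ge3$. The Cauchy--Schwarz Inequality applied to $x-x^\Gamma$ gives
\begin{equation}
\label{eq-degree}
|(Dx)_v-\lambda^*|^2\le q\,(E(x)-\lambda^*)
\end{equation}
for every weighting $x$ and every $v\in P_\Gamma$.

\begin{lemma}
\label{lm-rigid}
Let $\Gamma$ and $\Gamma'$ be models, and let $S$ be a connected set of vertices of $\Gamma$ containing the ball of radius four around the root. If $\varphi:S\to P_{\Gamma'}$ satisfies $D(\varphi(u),\varphi(v))\le D(u,v)$ for all $u\ne v$, then $\varphi$ is an injective color-preserving graph homomorphism to $\Gamma'$.
\end{lemma}

\begin{proof}
Edges are the only pairs with $D=0$, so $\varphi$ is a homomorphism to $\Gamma'$. It is injective since $D(u,v)<q$ for $u\ne v$. Vertices of different colors have $D\le1$, so their images have different colors. All seven colors occur in $S$, and hence $\varphi$ permutes the colors. All adjacencies between colors occur in $S$ too, so the permutation is an automorphism of the graph with edges $OA$, $AB$, $BC$, $CA$, $AX$, $XY$ and $YZ$. The only non-trivial automorphism swaps $B$ and $C$. It cannot arise, since a $B$-vertex has two $C$-neighbors and a $C$-vertex has just one $B$-neighbor.
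\end{proof}

Let $\FF$ be the family of all $q$-multigraphs with at most $k$ vertices that map to $P_\Gamma$ for no model $\Gamma$. Here $k=m+3^{22}$, and $m$ is sufficiently large in terms of $q$. Every $W_\Gamma$ is $\FF$-free, so $\pi_q(\FF)\ge q-\lambda^*$. In the next two subsections, we show that the optimal multigraphons are exactly the multigraphons $W_\Gamma$, up to weak isomorphism.

\subsection{Proof of Theorem~\ref{thm-elusive} -- recovering the colors}

Let $W$ be optimal, and take $V$, $x$, $p$ and $\lambda\le\lambda^*$ from Lemma~\ref{lm-gram}. Consider a sequence $v_1,v_2,\ldots$ of at most $k$ vectors of $V$, with repetitions allowed. As $V$ is $\FF$-free, there are a model $\Gamma$ and points $\varphi_i\in P_\Gamma$ with $D(\varphi_i,\varphi_j)\le\ip{v_i}{v_j}$ for all $i\ne j$. We call this a \emph{placement} of the sequence. Placements have three immediate properties.
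\begin{enumerate}[(P1)]
\item Two entries with inner product at most one receive different colors.
\item Two orthogonal entries are placed at adjacent vertices of $\Gamma$.
\item Two entries placed at the same vertex of $\Gamma$ are equal and have squared norm $q$.
\end{enumerate}

By sampling according to $x$, we find $v_1,\ldots,v_m\in V$ whose mean $\hat p$ satisfies $\|\hat p-p\|^2\le q/m$. Fix this \emph{sample}. We have $\|\hat p\|^2=\lambda+\|\hat p-p\|^2\le\lambda^*+q/m$, and $\ip v{\hat p}\le\lambda^*+q/\sqrt m$ for all $v\in V$.

Consider a placement of any sequence extending the sample, and let $\nu$ be the empirical distribution of $\varphi_1,\ldots,\varphi_m$. Then $E(\nu)\le\|\hat p\|^2+q/m\le\lambda^*+2q/m$. By \eqref{eq-degree}, every entry $v_j$ satisfies
$$\sum_{i=1}^m\big(\ip{v_j}{v_i}-D(\varphi_j,\varphi_i)\big)\le3q\sqrt m.$$
The terms with $i\ne j$ are non-negative integers, and a term with $i=j$ is at least $-q$. Hence, for every $j$,
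\begin{equation}
\label{eq-exact}
\ip{v_j}{v_i}=D(\varphi_j,\varphi_i)\quad\mbox{for all but at most $4q\sqrt m$ indices $i\le m$.}
\end{equation}

Fix one placement of the sample, and let $S$ be the ball of radius four around the root of its model. Following the edges from the root, we get from \eqref{eq-sos} that $\nu$ differs from the optimal weighting by $O(m^{-1/2})$ on $S$. So for large $m$, each $s\in S$ receives more than $4q\sqrt m$ entries. By (P3), they are all equal to one vector $\tilde s\in V$. By \eqref{eq-exact}, $\ip{\tilde s}{\tilde s'}=D(s,s')$ for all $s,s'\in S$. Lemma~\ref{lm-rigid} now implies that, in every placement of a sequence extending the sample, each copy of $\tilde s$ receives the color of $s$.

Let $v$ be any entry of such a sequence. By \eqref{eq-exact}, the product $\ip v{\tilde s}$ is the value of $D$ between the image of $v$ and the image of some copy of $\tilde s$. So $v$ receives the color of $s$ if and only if $\ip v{\tilde s}\ge2$. This condition does not depend on the placement, and it defines a coloring of $V$. We conclude that every sequence of at most $3^{22}$ vectors of $V$ has a color-preserving placement.

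\subsection{Proof of Theorem~\ref{thm-elusive} -- exact structure}

Let $\Gamma$ now be the colored graph whose edges are the orthogonal pairs in $V$, with isolated vertices omitted. By (P2) and (P3), each of its subgraphs with at most $3^{22}$ vertices embeds in a model with colors preserved. In particular, $\Gamma$ is subcubic and all numbers $s_v$ are non-negative. By (P3), the only vector of color $O$ is $\tilde o$, and it belongs to $\Gamma$. Every vertex $v$ of $\Gamma$ has squared norm $q$: place a neighbor of $v$ together with four copies of $v$, and apply (P2) and (P3).

Let $\psi:V\to P_\Gamma$ fix the vertices of $\Gamma$ and send every other vector to the reservoir of its color. By (P1), vectors of the same color, equal or not, have inner product at least two. Hence $D(\psi(u),\psi(v))\le\ip uv$ for all $u,v\in V$. If $x'$ is the image of $x$ under $\psi$, then \eqref{eq-sos} gives
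$$\lambda^*\le E(x')\le\lambda\le\lambda^*.$$
So equality holds throughout. Since $x$ is positive, $W$ is the blow-up of $P_\Gamma$ with the weighting $x'$, all $s_v$ vanish, and $x_v=\rho(u,v)x_u$ on every edge.

It remains to show that $\Gamma$ is a model. As $s_v=0$, an embedding of $v$ and its neighbors in a model covers all neighbors of the image of $v$. So every ball of radius $20$ in $\Gamma$ is isomorphic to a ball in a model. Starting at any vertex, we can walk along the colors $Z\to Y\to X\to A$ and $A\to C\to B\to A$, unless we can step to the root. Each step multiplies the weight by at least $3/2$, so the root is reached. Every vertex of color $A$, $B$, $C$, $X$ or $Y$ has only one choice for its step. Hence the vertices of colors other than $Z$ form the same tree as in a model, and they split into cells accordingly.

Call two cells \emph{linked} if a $Z$-vertex has a neighbor in each. The following facts hold in models and can be checked in balls of radius $20$, so they hold in $\Gamma$.
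\begin{itemize}
\item Each cell is linked to exactly two others, and the $Y$-vertices of two linked cells are perfectly matched through two $Z$-vertices.
\item The three cells of level zero are pairwise linked, and so are the two children of any cell.
\item If two cells are linked, there is exactly one linked pair formed by a child of each.
\end{itemize}
By induction, the cells of each level form a single cycle, in which siblings are consecutive and follow the order of their parents. So $\Gamma$ is a model and $x'=x^\Gamma$.

We have also shown that $\pi_q(\FF)=q-1-\mu$. For $q=5$, the equation for $g$ reads $57g^2-154g+63=0$. Thus $g=(77-\sqrt{2338})/57$, and $\mu$ is irrational.

\subsection{Proof of Theorem~\ref{thm-elusive} -- twisting}

Fix a model $\Gamma$ and an integer $K$, and choose $n\ge1$ with $3\cdot2^n>K$. Obtain a model $\Gamma'$ by switching one of the matchings of level $n$. Then $W_{\Gamma'}$ is optimal too.

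Exchanging the signs $+$ and $-$ in a cell switches the matchings on both of its sides. By repeating this, the discrepancy between $\Gamma$ and $\Gamma'$ can be moved next to any prescribed cell of level $n$. So once any such cell is deleted, the patterns $P_\Gamma$ and $P_{\Gamma'}$ are isomorphic by a map that preserves the weights and maps every cell, every reservoir and the root to itself. Sample at most $K$ points, and condition on the cell, reservoir or root containing each of them. Some cell of level $n$ is missed, so the sampled multigraph has the same conditional distribution for $\Gamma$ and $\Gamma'$. Hence $W_\Gamma$ and $W_{\Gamma'}$ agree on all densities of multigraphs with at most $K$ vertices.

Suppose that $W_\Gamma$ and $W_{\Gamma'}$ are weakly isomorphic. Let $S$ consist of the root and the cells of levels at most $n$ in $\Gamma$. The multigraph on $S$ with multiplicities $q-D$ has positive density in $W_\Gamma$, so it maps to $P_{\Gamma'}$. By Lemma~\ref{lm-rigid}, this map is an injective color-preserving homomorphism. It fixes the root and therefore preserves the levels. However, the $Y$- and $Z$-vertices of level $n$ form two cycles of length $6\cdot2^n$ in one of the models, and a single cycle of length $12\cdot2^n$ in the other. Neither graph embeds in the other. This contradiction, together with Proposition~\ref{prop-ff}, completes the proof of Theorem~\ref{thm-elusive}.

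\section{Concluding remarks}

Brown, Erd\H os and Simonovits also considered digraphs with at most $r$ arcs in each direction between two vertices, and solved their Tur\'an problems algorithmically for $r=1$~\cite{BES85}. Forbidding all admissible orientations of a family of $2r$-multigraphs gives a digraph problem with the same extremal function. So Theorem~\ref{thm-undec} shows that no such algorithm exists for any $r\ge2$.

It is shown in~\cite{GKL} that maximizing entropy need not single out a finitely forcible solution. For edge-colored complete graphs, this happens already in a class defined by finitely many forbidden subgraphs. Use the $32$ subsets of $\{1,\ldots,5\}$ as colors, read the largest element of a color as a multiplicity (zero for the empty set), and forbid the family from Theorem~\ref{thm-elusive} for $q=5$. A distribution on the subsets of $\{1,\ldots,j\}$ has at most $j$ bits of entropy, with equality only if it is uniform. Hence the entropy maximizers arise from the multigraphons $W_\Gamma$ by replacing each multiplicity $j$ with this uniform distribution. The twisting argument shows that none of them is finitely forcible.

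Finally, all Tur\'an densities are rational if $q\le4$, and we have found a finite family with a quadratic irrational density for $q=5$. We do not know whether a finite family of multigraphs can have a transcendental Tur\'an density.

\end{document}
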